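\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\pp}{\mathbin{\square}}
\newcommand{\ext}[1]{\langle #1\rangle}

\begin{document}

\title{\bf Joyal's $\Theta$-categories\\ as a model of weak $\omega$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1997 Joyal proposed to define a weak $\omega$-category as a presheaf on the category of Batanin trees in which every inner horn has a filler. We establish the homotopy theory of this definition in every dimension $1\le n\le\omega$. These presheaves admit functor categories, and they are exactly the fibrant objects of the model structure of Cisinski and Joyal. Inverting their local surjections gives the $(\infty,n)$-categories when $n$ is finite, and the coinductive theory of $(\infty,\infty)$-categories when $n=\omega$. We also characterise Ara's $n$-quasi-categories by inner horns and equivalence extensions, which was known for $n\le2$, and we show that every $\Theta$-category has an underlying weak $\omega$-category in the sense of Batanin and Leinster.
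\end{abstract}

\section{Introduction}

\paragraph{Motivation.}
Batanin trees give rise to two kinds of definition of weak $\omega$-category. In the algebraic definition of Batanin and Leinster~\cite{batanin,leinster}, each tree comes with specified composition and coherence operations. Dean, Finster, Markakis, Reutter and Vicary~\cite{dfmrv} showed that these operations, and the free $\omega$-categories on computads, can be generated inductively. In Joyal's definition~\cite{joyal-disks} no operations are specified. The trees form a category $\Theta$, and a \emph{$\Theta$-category} is a presheaf on $\Theta$ in which every inner horn has a filler. This is Definition~J of Leinster's survey~\cite{survey}. Using only trees of height at most $n$ gives the \emph{$\Theta_n$-categories}, and for $n=1$ these are the quasi-categories.

Quasi-categories are useful because they admit functor categories, they are the fibrant objects of a model structure, and they agree with the other models of $(\infty,1)$-categories. To our knowledge, none of this has been established for Joyal's definition above dimension two. We prove all three statements for every $1\le n\le\omega$.

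\paragraph{Functor categories.}
The main combinatorial result is that inner anodyne maps are stable under pushout-product with monomorphisms (Theorem~\ref{thm:product}). Hence $X^A$ is a $\Theta_n$-category whenever $X$ is one. A product of two trees has many cells, and their boundaries involve products of ever more trees. We do not list these cells. We match them in pairs, by structural induction on the two trees, so that each pair is added by filling one inner horn. The same matching controls the spine inclusions, which express the Segal condition.

\paragraph{The model structure.}
Cisinski and Joyal considered the model structure on presheaves on $\Theta_n$ generated by the spine inclusions~\cite{joyal-crm,ara}. We prove that its fibrant objects are exactly the $\Theta_n$-categories (Theorem~\ref{thm:model}).

Ara~\cite{ara} observed that this model structure has too few weak equivalences to describe $(\infty,n)$-categories when $n\ge2$. He localised it further, and called the resulting fibrant objects \emph{$n$-quasi-categories}. We show that these are the $\Theta_n$-categories with one further extension property for each leaf of each tree (Theorem~\ref{thm:complete}).

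\paragraph{Equivalences.}
Ara's observation does not require a change in Joyal's objects. It is enough to use the right equivalences. Following~\cite{dfmrv}, call a map a \emph{local surjection} if it is surjective on the $k$-arrows with any given boundary, for every $k$. For finite $n$ we also require an equivalence on the spaces of $n$-arrows.

We prove that inverting the local surjections of $\Theta_n$-categories gives Rezk's $(\infty,n)$-categories when $n$ is finite. For $n=\omega$ it gives the localisation of $(\infty,\infty)$-categories at the surjective functors (Theorem~\ref{thm:localisation}). This is the theory in which coinductively invertible arrows count as equivalences; see~\cite{orw} for its relation to other limits of the finite theories.

\paragraph{Comparison with the algebraic definition.}
A choice of horn fillers makes the globular set underlying a $\Theta$-category into a weak $\omega$-category in the sense of~\cite{batanin,leinster,dfmrv} (Theorem~\ref{thm:algebraic}). We do not prove that this functor is an equivalence of homotopy theories.

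\paragraph{Earlier work.}
The case $n=1$ is due to Joyal~\cite{joyal-crm}. Berger~\cite{berger02,berger07} developed the combinatorics of $\Theta$ and of its horns. For $n=2$, Oury~\cite{oury} introduced a variant of the inner horns, together with equivalence extensions, and studied their pushout-products. Maehara~\cite{maehara} proved that these maps characterise the $2$-quasi-categories, and compared Oury's horns with Joyal's. His theorem is the closest predecessor of our results. Gindi~\cite{gindi} extended Oury's horizontal horns to general wreath products.

Our matchings are those of discrete Morse theory~\cite{forman,kozlov}. Moss~\cite{moss} and Henry~\cite{henry} have used such matchings to construct anodyne maps of simplicial sets. The passage to Segal spaces follows Joyal and Tierney~\cite{jt} and Ara~\cite{ara}.

\section{Batanin trees and their cells}

A \emph{Batanin tree} is a finite list $T=[T_1,\dots,T_m]$ of Batanin trees, its \emph{branches}. The empty list is written $\bullet$. The \emph{degree} $|T|=\sum_i(1+|T_i|)$ is the number of edges. The \emph{disks} are $D_0=\bullet$ and $D_{k+1}=[D_k]$. We write $S\cdot T$ for the concatenation of two lists.

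The tree $T$ generates a strict $\omega$-category with objects $0,\dots,m$, which we call its \emph{vertices}, and with $\Hom(i,j)=T_{i+1}\times\dots\times T_j$ for $i\le j$. The category $\Theta_n$ consists of the trees of height at most $n$ and the strict functors between them, and $\Theta=\Theta_\omega$. We fix $1\le n\le\omega$. Explicitly~\cite{berger07}, a map
\[[U_1,\dots,U_r]\to[T_1,\dots,T_m]\]
consists of a monotone function $\varphi:\{0,\dots,r\}\to\{0,\dots,m\}$ and a \emph{component} $U_a\to T_i$ for each $a$ and $i$ with $\varphi(a-1)<i\le\varphi(a)$.

\begin{definition}
We define three classes of maps inductively. A map is
\begin{itemize}
\item a \emph{degeneracy} if $\varphi$ is surjective and its components are degeneracies;
\item a \emph{cover} if $\varphi(0)=0$, $\varphi(r)=m$, and its components are covers;
\item an \emph{immersion} if $\varphi(a)=\varphi(0)+a$ for all $a$, and its components are immersions.
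\end{itemize}
\end{definition}

\noindent Degeneracies are covers, and covers are closed under composition. A \emph{cellular set} is a presheaf on $\Theta_n$. We identify a tree with the presheaf it represents. A \emph{cell} of a cellular set $X$ is an element $x:U\to X$ which does not factor through a non-identity degeneracy. Its \emph{shape} is $U$, and its degree is $|x|=|U|$. A \emph{$k$-arrow} of $X$ is any map $D_k\to X$. The \emph{boundary} $\partial T\subset T$ contains all cells except the identity. We use the following known facts.

\begin{proposition}[\cite{berger02,berger07,br}]\label{prop:facts}
\leavevmode
\begin{enumerate}
\item Every element of a cellular set is uniquely a degeneracy of a cell. Every monomorphism is a transfinite composite of pushouts of maps $\partial T\to T$.
\item Every map of trees factors uniquely as a cover followed by an immersion. In particular, if $gf$ is a cover then so is $g$.
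\item The cells of $T$ form the face poset of a regular CW ball of dimension $|T|$. In particular, each cell of degree $|T|-2$ lies in exactly two cells of degree $|T|-1$.
\end{enumerate}
\end{proposition}

The homs of a finite product of trees are again finite products of trees, so the cells of such a product can be described inductively. A cell is a strictly increasing chain of vertices $v_0<\dots<v_r$, together with a \emph{label} on each step, which is a cell of $\Hom(v_{a-1},v_a)$. It follows by induction that these cells are monomorphisms. We write $x\le y$ if $x$ factors through $y$. This means that each vertex of $x$ is a vertex of $y$, and each label of $x$ factors through the product of the corresponding labels of $y$.

\begin{lemma}\label{lem:cover}
Let $y:V\to T^1\times\dots\times T^p$ be a cell. Let $f:U\to V$ be a map such that every projection of $yf$ is a cover. Then $f$ is a cover.
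\end{lemma}
\begin{proof}
We use induction on $V$. The map $yf$ sends the first and last vertices of $U$ to the least and greatest vertices of the product. Since $y$ is strictly increasing on vertices, $f$ preserves first and last vertices. Now take a component $U_a\to V_b$ of $f$, and compose it with the label of $y$ of shape $V_b$. The projections of this composite are components of the projections of $yf$, so they are covers. The inductive hypothesis applies.
\end{proof}

\begin{definition}
A \emph{face} of $T$ is a cell $\delta$ of degree $|T|-1$. It is \emph{inner} if it is a cover. The \emph{horn} $\Lambda^\delta T\subset T$ contains every cell except the identity and $\delta$. By Proposition~\ref{prop:facts}(3), it is the union of the other faces.

A \emph{$\Theta_n$-category} is a cellular set with the extension property for the inner horn inclusions $\Lambda^\delta T\to T$. An \emph{inner fibration} is a map with the right lifting property for these inclusions. The \emph{inner anodyne} maps are the saturated class that they generate.
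\end{definition}

\begin{example}
The tree $[D_1,D_1]$ describes two horizontally composable $2$-arrows. It has four outer faces, which are the whiskerings of one of these $2$-arrows by the source or target of the other. It has two inner faces, both of shape $[[\bullet,\bullet]]$. They express the horizontal composite as a vertical composite of whiskerings, in the two possible orders.
\end{example}

\noindent We regard a simplicial set $K$ as the cellular set $[T_1,\dots,T_m]\mapsto K_m$. This embedding preserves limits and colimits. It sends $\Delta^m$ to $[\bullet,\dots,\bullet]$, and inner horns to inner horns. We write $J^m$ for the nerve of the contractible groupoid on $\{0,\dots,m\}$, and $J=J^1$. The pushout-product of maps $f$ and $g$ is written $f\pp g$.

\section{Inner anodyne maps}

\subsection{Collapses}

\begin{lemma}\label{lem:attach}
Let $A\subset B$ be cellular sets, let $y:U\to B$ be a cell, and let $\delta$ be an inner face of $U$ such that $y\delta$ is a cell. Suppose that neither $y$ nor $y\delta$ lies in $A$, and that $y$ maps $\Lambda^\delta U$ into $A$. Then $A\to A\cup\im y$ is a pushout of $\Lambda^\delta U\to U$.
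\end{lemma}
\begin{proof}
The elements of $U$ outside the horn are the degeneracies of the identity and of $\delta$. By Proposition~\ref{prop:facts}(1), $y$ maps them bijectively to the elements of $A\cup\im y$ outside $A$.
\end{proof}

\begin{definition}
Let $P$ be a finite poset with a degree function. A \emph{collapse} of $P$ is a partition into a list of pairs $x_1<y_1,\ \dots,\ x_p<y_p$, with $|y_i|=|x_i|+1$, such that the union of each initial segment of the list is downward closed in $P$.
\end{definition}

\noindent Let $A\subset B$ be subobjects of a product of trees. Suppose that the cells of $B$ outside $A$ have a collapse in which each $x_i$ is an inner face of $y_i$. Then Lemma~\ref{lem:attach} applies to each pair in turn, so $A\to B$ is inner anodyne. We build collapses with the following standard device~\cite{kozlov}.

\begin{lemma}\label{lem:patch}
Let $g:P\to P'$ be a monotone map of finite posets. If each fibre of $g$ has a collapse, then so does $P$.
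\end{lemma}
\begin{proof}
Concatenate the collapses of the fibres along a linear extension of $P'$.
\end{proof}

\subsection{Products}

Let $S=[S_1,\dots,S_l]$ and $T=[T_1,\dots,T_m]$. A cell of $S\times T$ is \emph{interior} if both projections are degeneracies. Equivalently, it lies outside $\partial S\times T\cup S\times\partial T$. We write $I(S,T)$ for the poset of interior cells. An interior cell is a path from $(0,0)$ to $(l,m)$ with steps of three kinds:
\begin{itemize}
\item $(i-1,j)\to(i,j)$, labelled by $S_i$ itself;
\item $(i,j-1)\to(i,j)$, labelled by $T_j$ itself;
\item $(i-1,j-1)\to(i,j)$, labelled by any element of $I(S_i,T_j)$.
\end{itemize}
Exactly one interior cell has the vertex $(l,0)$. It has shape $S\cdot T$, and we give it the same name. It is maximal in $I(S,T)$, since any cell above it has that vertex. Let $Q(S,T)$ be the poset obtained from $I(S,T)$ by adjoining a greatest element $\top$ of degree $|S|+|T|+1$.

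\begin{proposition}\label{prop:shuffle}
The posets $I(S,T)\setminus\{S\cdot T\}$ and $Q(S,T)$ have collapses.
\end{proposition}
\begin{proof}
A collapse of the first poset gives one of the second, by appending the pair $S\cdot T<\top$. We construct a collapse of the first by induction on $|S|+|T|$.

Let $x\ne S\cdot T$ be interior. Let $i$ be least such that $(i,0)$ is not a vertex of $x$, and let $j$ be least such that $(i,j)$ is a vertex of $x$. Then $i,j\ge1$. If $x\le y$, then $i(x)\le i(y)$, and in case of equality $j(x)\ge j(y)$. So $x\mapsto(i,-j)$ is monotone for the lexicographic order.

A path in the fibre over $(i,-j)$ runs from $(0,0)$ through $(i-1,0)$ to $(i-1,j-1)$, and this part is forced. It then reaches $(i,j)$ in one of two ways. It may take a diagonal step, with any label in $I(S_i,T_j)$. Or it may pass through the corner $(i-1,j)$. The product of the two labels at the corner is the whole of $S_i\times T_j$, so the corner lies above every diagonal step. A diagonal step labelled $z$ contributes $1+|z|$ to the degree, and the corner contributes $2+|S_i|+|T_j|$. These choices therefore form a copy of $Q(S_i,T_j)$, with degrees shifted by one.

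The fibre is the product of $Q(S_i,T_j)$ with the poset of continuations from $(i,j)$ to $(l,m)$. Projecting to the second factor, the inductive hypothesis and Lemma~\ref{lem:patch} give a collapse of the fibre. A second use of Lemma~\ref{lem:patch} completes the proof.
\end{proof}

\begin{example}
The square $D_1\times D_1$ has three interior cells: the diagonal and two triangles. The product $D_2\times D_2$ has five. Three of them take the diagonal step, labelled by the cells just listed, and the other two pass through a corner. Our collapse pairs the diagonal label with one triangle. It pairs the other triangle with the corner $(0,1)$, and leaves the corner $(1,0)$ unmatched.
\end{example}

\begin{theorem}\label{thm:product}
If $f$ is inner anodyne and $g$ is a monomorphism, then $f\pp g$ is inner anodyne. In particular, if $X$ is a $\Theta_n$-category, then so is $X^A$ for every cellular set $A$.
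\end{theorem}
\begin{proof}
It suffices to treat the inclusion
\[\Lambda^\delta S\times T\ \cup\ S\times\partial T\ \longrightarrow\ S\times T,\]
where $\delta:S'\to S$ is an inner face. The missing cells are those of $I(S,T)$, together with those of $I(S',T)$, included along $\delta\times\mathrm{id}$. No cell of the first kind lies below a cell of the second kind.

Put $c=S\cdot T$ and $c'=S'\cdot T$. Since $\delta$ preserves the last vertex, $c'$ has the vertex $(l,0)$. Hence $c'<c$, and $c$ is the only cell of $I(S,T)$ above $c'$. Moreover $|c|=|c'|+1$. We obtain a collapse of the missing cells by listing
\begin{enumerate}
\item a collapse of $I(S',T)\setminus\{c'\}$,
\item a collapse of $I(S,T)\setminus\{c\}$,
\item the pair $c'<c$.
\end{enumerate}
Both projections of every missing cell are covers. By Lemma~\ref{lem:cover}, each pair consists of a cell and an inner face of it.
\end{proof}

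\subsection{Spines}

The \emph{spine} $\Sp T\subset T$ is the union of the images of the immersions $D_k\to T$. It is the pasting diagram of $T$, formed in cellular sets. Write $\Cov(T)$ for the poset of cells of $T$ which are covers.

\begin{proposition}\label{prop:spine}
The cells of $T$ outside $\Sp T$ have a collapse by inner faces. Hence $\Sp T\to T$ is inner anodyne.
\end{proposition}
\begin{proof}
Factor each cell as a cover followed by an immersion $T'\to T$. The subobject $T'$ depends monotonically on the cell, and the cell lies in the spine exactly when $T'$ is a disk. The fibre over $T'$ is $\Cov(T')$, and all inclusions between its elements are covers by Lemma~\ref{lem:cover}. By Lemma~\ref{lem:patch}, it suffices to show that $\Cov(T)$ has a collapse whenever $T=[T_1,\dots,T_m]$ is not a disk.

If $m=1$, then $\Cov(T)\cong\Cov(T_1)$, and we conclude by induction. Suppose that $m\ge2$. For $w\in\Cov(T)$ we construct the least cell $\bar w\ge w$ having $1$ as a vertex. If $w$ already has this vertex, then $\bar w=w$. Otherwise its first step goes from $0$ to some $v\ge2$, and its label is a cell $z$ of $T_1\times R$, where $R=T_2\times\dots\times T_v$. The projections of $z$ are degeneracies of unique cells $x$ of $T_1$ and $y$ of $R$. We let $\bar w$ be $w$ with this step replaced by two steps labelled $x$ and $y$.

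The cell $\bar w$ is a cover by Proposition~\ref{prop:facts}(2). Since it is the least cell above $w$ with the vertex $1$, the map $w\mapsto\bar w$ is monotone. Consider a non-empty fibre, and let $X$ and $Y$ be the shapes of the first two labels of $\bar w$. The fibre consists of $\bar w$ and one cell for each $z\in I(X,Y)$. As in the proof of Proposition~\ref{prop:shuffle}, it is a copy of $Q(X,Y)$ with shifted degrees, so it has a collapse. Lemma~\ref{lem:patch} now applies.
\end{proof}

\begin{proposition}\label{prop:converse}
Let $W$ be a class of maps which contains the spine inclusions and has the two-out-of-three property. Suppose that the monomorphisms in $W$ are stable under pushout. Then $W$ contains the inner horn inclusions.
\end{proposition}
\begin{proof}
We use induction on $|T|$. Suppose that $T$ has an inner face, so that it is not a disk, and take the collapse of Proposition~\ref{prop:spine}. Its last pair consists of $T$ and an inner face $\delta_0$. The earlier pairs attach horns of smaller degree, so $\Sp T\to\Lambda^{\delta_0}T$ is in $W$. Hence so is $\Lambda^{\delta_0}T\to T$.

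Any other inner face $\delta$ is paired with a cover $\rho<\delta$ of degree $|T|-2$. By Proposition~\ref{prop:facts}(3), $\rho$ lies in exactly one other face $\delta'$. This face is inner by Proposition~\ref{prop:facts}(2), and it occurs in a later pair because it lies above $\rho$. Let $K\subset T$ be the subobject containing all cells except $T$, $\delta$, $\delta'$ and $\rho$.

By Lemma~\ref{lem:cover}, $\rho$ is an inner face of both $\delta$ and $\delta'$. So $K\to\Lambda^\delta T$ and $K\to\Lambda^{\delta'}T$ are pushouts of inner horns of smaller degree, and they lie in $W$. Thus $\Lambda^\delta T\to T$ is in $W$ if $\Lambda^{\delta'}T\to T$ is. We conclude by downward induction on the position of $\delta$ in the collapse.
\end{proof}

\noindent For example, let $N$ be the nerve of a strict $\omega$-category, and let $W$ consist of the maps $f$ for which $\Hom(f,N)$ is bijective. We recover the fact that $N$ has unique inner fillers.

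\subsection{Invertible arrows}

Let $k<n$. A map $U\to D_k$ either factors through $\partial D_k$ or is a degeneracy. The degeneracies correspond to the nodes $v$ of $U$ at height $k$: the degeneracy $\pi_v$ keeps only the path from the root to $v$. We write $U_v$ for the subtree with root $v$.

For a simplicial set $K$, the \emph{suspension} $\Sigma^kK\to D_k$ is an isomorphism over $\partial D_k$, and the lifts of $\pi_v$ are the maps $U_v\to K$. Thus $\Sigma^kJ$ is the nerve of the walking invertible $(k+1)$-arrow. For a cellular set $A$ over $D_k$, put
\[A\ext K=A\times_{D_k}\Sigma^kK.\]
The vertex $0$ of $J$ gives a monomorphism $A\to A\ext J$.

\begin{definition}
For a node $v$ of $T$ at height $k<n$, regard $T$ as lying over $D_k$ via $\pi_v$, and let
\[e_{T,v}:\ T\cup(\partial T)\ext J\longrightarrow T\ext J\]
be the inclusion. When $v$ is a leaf, we call $e_{T,v}$ an \emph{equivalence extension}. We count the root of $\bullet$ as a leaf, so that $\{0\}\to J$ is the only equivalence extension of height $0$.
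\end{definition}

\begin{proposition}\label{prop:words}
If $v$ is not a leaf, then $e_{T,v}$ is inner anodyne.
\end{proposition}
\begin{proof}
Let $T_v$ have vertices $0,\dots,m$, where $m\ge1$, and let $A$ be the domain of $e_{T,v}$. An element of $T\ext J$ outside $(\partial T)\ext J$ is a degeneracy $U\to T$ together with a letter $0$ or $1$ on each vertex of $U_v$. It is a cell exactly when $U$ arises from $T$ by adding leaves directly above $v$, each of which separates two different letters. The cells outside $A$ are therefore the tuples
\[w=(w_0,\dots,w_m)\ne(0,\dots,0)\]
of non-empty alternating words in $0$ and $1$. Here $w_i$ lists the letters over the vertex $i$ of $T_v$.

The \emph{index} of $w$ is the least $i$ with $w_i\ne0$. Its \emph{marked letter} is the last letter of $w_i$ if $i<m$, and the first letter of $w_i$ if $i=m$. Call $w$ \emph{upper} if the marked letter is $0$, and \emph{lower} otherwise. Deleting the marked letter is a bijection from upper cells to lower cells, and it preserves the index. Since $m\ge1$, the marked letter of an upper cell is neither first nor last in the whole tuple. So its deletion is an inner face.

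List the resulting pairs $(x,y)$ by increasing degree, and within each degree by decreasing index. We check the hypothesis of Lemma~\ref{lem:attach}. Take a cell of the relevant horn of $y$ whose image is not in $A$. It is obtained by deleting letters from $y$, and its image is a degeneracy of the cell $z$ given by then merging repeated letters.

If $|z|<|x|$, then $z$ belongs to an earlier pair. Otherwise $|z|=|x|$, and $z$ arises by deleting one unmarked letter. Either $z$ has the same index and marked letter as $y$, and so is upper, or $w_i$ has become $0$ and $z$ has greater index. In both cases $z$ belongs to an earlier pair.
\end{proof}

\begin{lemma}\label{lem:cells}
Let $A\to B$ be a monomorphism over $D_k$. Then $B\cup A\ext J\to B\ext J$ is a transfinite composite of pushouts of maps $e_{U,v}$. Here $v$ has height $k$, and $U$ is the shape of a cell of $B$ outside $A$.
\end{lemma}
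\begin{proof}
Attach the cells of $B$ one at a time. Pullback preserves colimits, so a cell lying over $\pi_v$ contributes a pushout of $e_{U,v}$. A cell lying over $\partial D_k$ contributes an isomorphism.
\end{proof}

\section{The model structure}

A \emph{trivial fibration} is a map with the right lifting property for all monomorphisms. A \emph{localiser} is a class of maps which contains the trivial fibrations, has the two-out-of-three property, and whose monomorphisms form a saturated class.

We use the following theorem of Cisinski~\cite[Section~2.4]{cisinski}. Let $\mathcal A$ be the saturation of a set of monomorphisms. Suppose that $\mathcal A$ contains $g\pp(\{\epsilon\}\to J)$ for $\epsilon=0,1$ and every monomorphism $g$, and is stable under pushout-product with $\{0,1\}\to J$. Then there is a cofibrantly generated model structure whose cofibrations are the monomorphisms, and in which the maps of $\mathcal A$ are weak equivalences. Its fibrant objects, and the fibrations between them, are detected by lifting against $\mathcal A$. Moreover, a left adjoint out of it is left Quillen if it preserves cofibrations and sends $\mathcal A$ to weak equivalences.

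\begin{theorem}\label{thm:model}
For $1\le n\le\omega$, there is a cartesian model structure $\mathcal M$ on cellular sets with the following properties.
\begin{enumerate}
\item The cofibrations are the monomorphisms.
\item The fibrant objects are exactly the $\Theta_n$-categories.
\item The fibrations between fibrant objects are the inner fibrations with the right lifting property for $\{0\}\to J$.
\item The weak equivalences form the least localiser containing the spine inclusions.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\mathcal A$ be the saturation of the inner horn inclusions and $\{0\}\to J$. For a monomorphism $g$, Lemma~\ref{lem:cells} with $k=0$ and Proposition~\ref{prop:words} show that $g\pp(\{0\}\to J)$ is in $\mathcal A$. The same holds for $\{1\}\to J$ by symmetry. Together with Theorem~\ref{thm:product}, this shows that $\mathcal A$ is stable under pushout-product with all monomorphisms.

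Cisinski's theorem now gives a model structure satisfying (1) and (3). It satisfies (2) because $\{0\}\to J$ has a retraction, so that every object extends along it.

Let $p$ be a fibration between fibrant objects and $g$ a monomorphism. By the stability of $\mathcal A$, the pullback-power of $p$ by $g$ is again such a fibration. So if $f$ is a trivial cofibration, then $f\pp g$ lifts against every such $p$, and is a trivial cofibration. Hence $\mathcal M$ is cartesian.

The spine inclusions are weak equivalences by Proposition~\ref{prop:spine}. Conversely, let $W$ be a localiser containing them. It contains the inner horn inclusions by Proposition~\ref{prop:converse}. It contains $\{0\}\to J$, which is a section of a trivial fibration. So it contains $\mathcal A$.

Given a weak equivalence $X\to Y$, choose $Y\to Y'$ in $\mathcal A$ with $Y'$ fibrant. Factor $X\to Y'$ as a map in $\mathcal A$ followed by a map that lifts against $\mathcal A$. The second map is a fibration and a weak equivalence, so it is a trivial fibration. Hence $X\to Y$ is in $W$, which proves (4).
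\end{proof}

\section{Comparison to other notions of higher category}

\subsection{Segal spaces}

A \emph{$\Theta_n$-space} is a presheaf of spaces on $\Theta_n$. It is \emph{Segal} if it is local for the spine inclusions. It is \emph{complete} if it is also local for $D_k\to\Sigma^kJ$ for all $0\le k<n$. The complete Segal $\Theta_n$-spaces are Rezk's $(\infty,n)$-categories~\cite{rezk}; for $n=\omega$ see~\cite{loubaton}. We write $\mathsf{Cat}_n$ for their $\infty$-category. We write $\mathsf{Seg}_n$ for the larger $\infty$-category of Segal $\Theta_n$-spaces which are local for $\{0\}\to J$.

For a $\Theta_n$-category $X$, the derived mapping space from $A$ is the Kan complex
\[\Map(A,X)_m=\Hom(A\times J^m,X).\]

\begin{proposition}\label{prop:segal}
The model category $\mathcal M$ presents $\mathsf{Seg}_n$. The equivalence sends a $\Theta_n$-category $X$ to the $\Theta_n$-space $T\mapsto\Map(T,X)$.
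\end{proposition}
\begin{proof}
We present $\mathsf{Seg}_n$ by localising the injective model structure on simplicial presheaves, which is the Reedy structure~\cite{br}. The inclusion $c$ of cellular sets as discrete simplicial presheaves preserves monomorphisms. It sends $\mathcal A$ to weak equivalences by Proposition~\ref{prop:converse}, so it is left Quillen.

Let $t$ be the colimit-preserving functor in the other direction which sends $T\times\Delta^m$ to $T\times J^m$. The functor $\Delta^m\mapsto J^m$ extends to a left Quillen functor from the Kan--Quillen to the Joyal model structure~\cite{jt}. The embedding of the Joyal model structure into $\mathcal M$ is also left Quillen, since it preserves inner horns and $J$. As $\mathcal M$ is cartesian, it follows that $t$ is left Quillen for the Reedy structure. We have $tc=\mathrm{id}$, so $t$ inverts the localising maps and descends to the localisation.

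Both derived functors preserve colimits, and $ct$ restricts on $\Theta_n$ to the Yoneda embedding. A colimit-preserving functor out of $\mathsf{Seg}_n$ is determined by this restriction, so $ct\simeq\mathrm{id}$. The stated formula is the right adjoint of $t$.
\end{proof}

\subsection{Higher quasi-categories}

Let $\mathcal M^c$ be the left Bousfield localisation of $\mathcal M$ at the maps $D_k\to\Sigma^kJ$ for $k<n$. It presents $\mathsf{Cat}_n$ by Proposition~\ref{prop:segal}. For finite $n$, Theorem~\ref{thm:model}(4) identifies it with Ara's model structure~\cite{ara}, whose fibrant objects are the $n$-quasi-categories.

\begin{theorem}\label{thm:complete}
A cellular set is fibrant in $\mathcal M^c$ if and only if it has the extension property for the inner horn inclusions and the equivalence extensions.
\end{theorem}
\begin{proof}
Suppose that $X$ has these extensions, and let $A\to B$ be a monomorphism. Apply Lemma~\ref{lem:cells} to $A\times D_k\to B\times D_k$. With Proposition~\ref{prop:words}, this shows that $X$ extends along $(A\to B)\pp(D_k\to\Sigma^kJ)$. Hence $\Map(\Sigma^kJ,X)\to\Map(D_k,X)$ is a trivial Kan fibration, and $X$ is local.

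Conversely, we show by induction on $|T|$ that each equivalence extension $e_{T,v}$ is a weak equivalence of $\mathcal M^c$. By Lemma~\ref{lem:cells}, Proposition~\ref{prop:words} and the inductive hypothesis, $\partial T\to(\partial T)\ext J$ is a trivial cofibration. So is its pushout $T\to T\cup(\partial T)\ext J$. It therefore suffices to show that $T\to T\ext J$ is a weak equivalence.

Since $v$ is a leaf, only one cell of $\Sp T$ does not lie over $\partial D_k$. So $\Sp T\to(\Sp T)\ext J$ is a pushout of $D_k\to\Sigma^kJ$. It remains to show that
\[s_K:(\Sp T)\ext K\longrightarrow T\ext K\]
is a weak equivalence for $K=J$.

If $K$ is a simplex, then $T\ext K$ is a tree. Its spine is included in $(\Sp T)\ext K$ by a pushout of the spine inclusion of the tree $\Sigma^kK$, so $s_K$ is a weak equivalence. Both sides of $s_K$ preserve monomorphisms, pushouts and sequential colimits in $K$. By the gluing lemma, $s_K$ is a weak equivalence for any union of faces of a simplex that all contain the vertex $0$, and so for the horns $\Lambda^m_0$. Finally, $J$ is built from $\{0\}$ by filling such horns, pairing each alternating word that begins with $1$ with the word obtained by prefixing $0$. Hence $s_J$ is a weak equivalence.
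\end{proof}

\subsection{Local surjections}

Let $f:X\to Y$ be a map of $\Theta_n$-categories or of $\Theta_n$-spaces. For finite $k\le n$, consider
\[f_k:\Map(D_k,X)\longrightarrow\Map(\partial D_k,X)\times_{\Map(\partial D_k,Y)}\Map(D_k,Y).\]
For $\Theta_n$-categories this pullback is a homotopy pullback, because $\partial D_k\to D_k$ is a cofibration.

\begin{definition}
The map $f$ is \emph{surjective} if every $f_k$ is surjective on components and, when $n$ is finite, $f_n$ is an equivalence. A surjective map of $\Theta_n$-categories is a \emph{local surjection} if it has the right lifting property for every $\partial D_k\to D_k$.
\end{definition}

\noindent The lifting property says that $f_k$ is surjective on vertices. So for $n=\omega$, a local surjection is just a map whose underlying map of globular sets is a local $\omega$-surjection in the sense of~\cite{dfmrv}.

Let $L$ be the reflection of Segal $\Theta_n$-spaces onto complete ones. For finite $n\ge1$ we use two known facts~\cite{rezk,gh,haugseng}. First, the unit $X\to LX$ is surjective on components of the space of objects, and on each hom it is the completion of a Segal $\Theta_{n-1}$-space. Second, a fully faithful and essentially surjective map between complete objects is an equivalence.

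\begin{lemma}\label{lem:unit}
The unit $X\to LX$ is surjective, and $L$ preserves surjective maps.
\end{lemma}
\begin{proof}
For finite $n$, the first claim follows from the first fact by induction on $n$.

Let $n=\omega$. Precomposition with the truncation $\Theta\to\Theta_p$ embeds $\Theta_p$-spaces into $\Theta$-spaces. This embedding preserves colimits, Segal objects and complete objects, and so commutes with $L$. Writing $X^{(p)}$ for the restriction of $X$ to $\Theta_p$, we have $X=\colim_pX^{(p)}$. The Segal and completeness conditions are finite limit conditions, so $LX=\colim_pLX^{(p)}$. A point in the target of the $k$-th comparison map of the unit comes from a finite stage $p>k$, where it can be lifted.

For the second claim, note that surjective maps compose. So it suffices to show that $g$ is surjective whenever $h$ and $gh$ are. The sphere $\partial D_k$ is built by attaching disks along their boundaries, so every sphere in the domain of $g$ lifts along $h$ up to homotopy. Over such a lift, the fibre of $(gh)_k$ maps to the corresponding fibre of $g_k$, which is therefore non-empty. For $k=n$ finite, the map on the spaces of $n$-arrows with the given boundary is an equivalence by two-out-of-three.
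\end{proof}

\begin{theorem}\label{thm:localisation}
The $\infty$-category obtained from the category of $\Theta_n$-categories by inverting the local surjections is equivalent to
\begin{itemize}
\item the $\infty$-category $\mathsf{Cat}_n$ of $(\infty,n)$-categories, if $n$ is finite;
\item the localisation of $\mathsf{Cat}_\omega$ at the surjective functors, if $n=\omega$.
\end{itemize}
\end{theorem}
\begin{proof}
Trivial fibrations are local surjections. By Ken Brown's lemma, inverting them inverts all weak equivalences between $\Theta_n$-categories. By Proposition~\ref{prop:segal}, our $\infty$-category is thus the localisation of $\mathsf{Seg}_n$ at the images of the local surjections.

These images are surjective. Conversely, every surjective map of $\mathsf{Seg}_n$ is represented by a fibration $f$ between $\Theta_n$-categories. Each $f_k$ is then a Kan fibration which is surjective on components, and hence on vertices. So $f$ is a local surjection. Our $\infty$-category is therefore the localisation of $\mathsf{Seg}_n$ at the surjective maps.

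By Lemma~\ref{lem:unit}, the reflection $L:\mathsf{Seg}_n\to\mathsf{Cat}_n$ and the inclusion both preserve surjective maps, and the unit is surjective. They induce inverse equivalences between the localisations at the surjective maps. This proves the theorem for $n=\omega$. For finite $n$, a surjective map of complete objects is essentially surjective and, by induction, fully faithful. It is therefore already an equivalence.
\end{proof}

\subsection{The underlying algebraic \texorpdfstring{$\omega$}{omega}-category}

Let $n=\omega$. Call a $\Theta$-category \emph{algebraic} if it has a chosen filler for each inner horn, and take as morphisms the maps preserving these choices. By Nikolaus~\cite{nikolaus}, this category is cocomplete, and the forgetful functor has a left adjoint $R$. The unit $A\to RA$ is built by attaching fillers, so it is inner anodyne and bijective on vertices. The following proof uses the endomorphism operad argument of~\cite{batanin,vdbg,bourke}.

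\begin{theorem}\label{thm:algebraic}
The functor sending an algebraic $\Theta$-category to its globular set of arrows lifts to the category of Batanin--Leinster weak $\omega$-categories and strict functors.
\end{theorem}
\begin{proof}
The objects $RD_k$ form a coglobular object, whose globular sum of shape $T$ is $R\Sp T$. Let $O$ be its coendomorphism globular operad. Write $\partial_jT$ for the truncation of $T$ at height $j$. A $k$-dimensional operation of shape $T$, where $T$ has height at most $k$, is a $k$-arrow of $R\Sp T$. It comes with operations of shape $\partial_{k-1}T$ giving its source and target, along the source and target inclusions. The operad $O$ acts naturally on the globular set $\Hom(RD_\bullet,X)$ of arrows of any algebraic $\Theta$-category $X$. It has just one $0$-dimensional operation. We show that it is contractible.

The tree $T$ has unique inner fillers, so there is a canonical map $p:R\Sp T\to T$. Uniqueness of fillers makes $p$ an inner fibration. It lifts against $\{0\}\to J$, because every map $J\to T$ is constant. It is a weak equivalence by Proposition~\ref{prop:spine} and two-out-of-three. By Theorem~\ref{thm:model}, $p$ is a trivial fibration.

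Parallel $k$-arrows in a tree of height at most $k$ are equal. So by induction on $k$, the map $p$ sends every operation to the strict composite of $T$. Now take two parallel operations of shape $\partial_{k-1}T$. They give a map $\partial D_k\to R\Sp T$, whose image under $p$ is the boundary of the strict composite of $T$. Lifting this composite along $p$ gives an operation with the required source and target.

Choose such lifts. Leinster's operad is initial among globular operads with a contraction~\cite{leinster}, so it maps to $O$. Its algebras are the weak $\omega$-categories of~\cite{dfmrv}, as shown there.
\end{proof}

\end{document}
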